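\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\pt}{\partial}
\newcommand{\dF}{{\det}_{\cF}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\def\ol#1{{\overline{#1}}}
\def\ddb{\sqrt{-1}\partial\overline{\partial}}
\def\we{\wedge}
\def\ke{K{\"a}hler-Einstein }
\def\ka{K{\"a}hler}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title{Kähler-Einstein volume forms for holomorphic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cF$ be a holomorphic foliation of any rank, with arbitrary singularities, on a compact \ka\ manifold. We prove that the \ke volume forms of its leaves vary in a plurisubharmonic way if the canonical bundle $K_\cF$ is nef, which extends a theorem of Brunella on foliations by curves. In the absence of singularities it suffices that $K_\cF$ be semi-positive along the leaves.
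\end{abstract}

\maketitle

\section{Introduction}
Canonical metrics of negative curvature are known to vary in a plurisubharmonic way in two situations. For families of canonically polarized manifolds this was shown by G.~Schumacher \cite{sch} and H.~Tsuji \cite{tsuji}. There are versions for twisted metrics \cite{paun}, for strongly pseudoconvex domains \cite{choi}, and, most recently, for singular metrics on compact \ka\ fibers \cite{lpwz}. For foliations by curves on compact \ka\ manifolds, M.~Brunella proved the corresponding fact for the Poincaré metrics of the leaves \cite{br03,br10}.

The first group of results requires the leaves to be the fibers of a map, and Brunella's theorem requires them to have dimension one. This note deals with the common generalization, which to our knowledge has been open: the leaves have any dimension, they may be dense, and they may run into singularities. The canonical bundle $K_\cF$ of such a foliation is known to be pseudo-effective unless there are rational curves in the leaves (\cite{c-p}, and \cite{ou} in the \ka\ case), but these results do not concern the metrics of the leaves.

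A leaf need not possess a \ke metric of negative curvature, just as a Riemann surface need not be hyperbolic. In the spirit of S.T.~Yau's intrinsic measure \cite{yau75} we use {\em subsolutions}. These are the possibly degenerate volume forms $e^v dV$ on a leaf that satisfy
\begin{equation}\label{eq:sub}
\det(v_{a\ol b})\geq e^{v}
\end{equation}
in the weak sense of Definition~\ref{de:sub}. Equality characterizes the volume forms of \ke metrics with Ricci curvature $-1$, and all \ke metrics below are normalized in this way. A smooth hermitian metric on $K_\cF$ induces volume forms on the leaves. We call a subsolution {\em bounded} if it is at most a constant multiple of this reference form.

\begin{theorem}\label{th}
Let $\cF$ be a holomorphic foliation of rank $r$ on a compact \ka\ manifold $X$. Suppose that
\begin{itemize}
\item[(a)] the canonical bundle $K_\cF$ is nef,

\noindent or

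\item[(b)] $\cF$ has no singularities, and $K_\cF$ carries a smooth hermitian metric whose curvature is semi-positive along the leaves.
\end{itemize}
Then every leaf possesses a largest bounded subsolution. Unless all of these vanish identically, their inverses are the restrictions of a singular hermitian metric on $K_\cF$ over $X$, whose curvature is a positive current.

If the tangent sheaf of $\cF$ is locally free, then all subsolutions are bounded. In this case the largest one is the volume form of the complete \ke metric on every leaf that has such a metric.
\end{theorem}

For $r=1$ the tangent sheaf is always locally free, and we recover Brunella's theorem for nef foliations. If the curvature in (b) is strictly positive along the leaves, then every leaf has a complete \ke metric by \cite[Theorem 4.4]{c-y}, and we obtain Schumacher's semi-positivity theorem with leaves in place of fibers.

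Case (b) is reduced to (a) by the following criterion. For fibrations it is due to M.~P\u aun \cite{paun}, and for projective $X$ the nefness of $K_\cF$ in (b) can also be derived from \cite{b-m}.

\begin{theorem}\label{th2}
Let $\cF$ be a foliation without singularities on a compact \ka\ manifold $(X,\omega)$, and let $\theta$ be the curvature form of a smooth hermitian metric on $K_\cF$. If $\theta+\omega$ is positive along the leaves, then its cohomology class is \ka.
\end{theorem}

We give two applications. The first shows that a single leaf constrains the whole foliation, and the second needs no hypothesis on $K_\cF$.

\begin{corollary}\label{co:one}
In the situation of Theorem~\ref{th} assume that the tangent sheaf is locally free and that one leaf carries a complete \ke metric. Then $c_1(K_\cF)^r\neq 0$, and the leaves that admit a holomorphic map of generic rank $r$ from $\C\times\Delta^{r-1}$ are all contained in one pluripolar set.
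\end{corollary}

\begin{corollary}\label{co:aff}
Let $\cF$ be any foliation on a projective manifold $X$, and let $H$ be an effective ample divisor containing its singularities. Then every leaf of $\cF|X\setminus H$ has a largest subsolution. Either these all vanish, or they define a singular hermitian metric on $K_\cF|X\setminus H$ with positive curvature current.
\end{corollary}

The method comes from the work of M.~Braun, Y.-J.~Choi, and G.~Schumacher on families of Calabi-Yau manifolds \cite{bcs}. They obtain a \ka\ form on the total space from a lower bound for the squared length $\varphi$ of horizontal lifts. The function $\varphi$ satisfies an elliptic equation on the fibers that involves the curvature of the relative canonical bundle, and the bound is supplied by the Green's function.

On a foliation the leafwise metrics are not known to be differentiable in transverse directions, so that $\varphi$ is not defined. We therefore add to the leafwise equation a small multiple $\kappa$ of the Monge-Ampère operator of $X$, by analogy with the classes $K_\cF+\kappa K_X$ of \cite{s-s}. The solutions are \ka\ forms on $X$. Their smallest eigenvalue takes the place of $\varphi$, and the maximum principle takes the place of the Green's function. The resulting estimate is uniform in $\kappa$. It is of Chern-Lu type \cite{lu}, and its use in a continuity method follows D.~Wu and S.T.~Yau \cite{w-y}.

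Nefness cannot be omitted from (a), even for $r=1$ (see Remark~\ref{re:nef}). For curves, Brunella removes this hypothesis by filling in certain ends of the leaves \cite{br10}. We do not have such a construction in higher rank. Nor do we claim that the largest subsolution is smooth on leaves without a complete \ke metric.

\section{Foliations on \ka\ manifolds}
Throughout, $X$ is a connected compact \ka\ manifold of dimension $n$. A {\em foliation} $\cF$ of rank $r\geq1$ is a saturated subsheaf $T_\cF\subset T_X$ of rank $r$ that is closed under the Lie bracket. The dual of its determinant is the line bundle $K_\cF$. The inclusion induces a holomorphic section of $\Lambda^rT_X\otimes K_\cF$, whose zeros are the {\em singularities} of $\cF$.

For the sake of Corollary~\ref{co:aff} we allow an effective divisor $E$, which is zero in all other applications. We set $\cL=K_\cF\otimes\cO_X(E)$ and multiply the above section by the canonical section of $\cO_X(E)$. This gives
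$$
\xi\in H^0(X,\Lambda^rT_X\otimes\cL),\qquad X^\circ=\{\xi\neq0\}.
$$
By {\em leaves} we mean the leaves of $\cF|X^\circ$ with their manifold topology.

In a {\em foliated chart} $z=(z',z'')$ of $X^\circ$ the plaques are the sets $z''={\rm const}$, and there is a unique frame $e$ of $\cL$ with $\xi=\pt_1\we\dots\we\pt_r\otimes e$. Fix a smooth hermitian metric $h$ on $\cL$, write $|e|^2_h=e^{-\rho}$, and let $\theta=\ddb\rho$ be its curvature form. Real $(1,1)$-forms will be identified with hermitian forms. If $\gamma$ is such a form, semi-positive along the leaves, we put
$$
\dF\gamma=e^{-\rho}\det(\gamma_{a\ol b})_{1\leq a,b\leq r}.
$$
For positive $\gamma$ this is the squared norm of $\xi$ with respect to $\gamma$ and $h$, so it extends smoothly to $X$.

\begin{definition}\label{de:sub}
Let $\alpha$ be a closed real $(1,1)$-form on $X$, and let $L$ be a leaf. An upper semi-continuous function $u:L\to[-\infty,\infty)$ is an {\em $\alpha$-subsolution} if the following holds. Whenever $q$ is smooth near a point $x\in L$ with $u(x)>-\infty$, and $u-q$ has a local maximum at $x$, then
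$$
\alpha+\ddb q\geq0\ \text{ on } T_xL \quad\text{and}\quad \dF(\alpha+\ddb q)(x)\geq e^{u(x)}.
$$
\end{definition}

This is the viscosity notion of \cite{egz}. For $\alpha=\theta$ it is the condition \eqref{eq:sub} on $v=\rho+u$, which only depends on the volume form $e^vdV$ and the complex manifold $L$. We then speak simply of subsolutions. Such a volume form is bounded if and only if $u$ is bounded from above.

The next lemma is Yau's Schwarz lemma \cite{yau-s} for volume forms. We include the proof because $u$ need not be smooth.

\begin{lemma}\label{le:schwarz}
Let $(M,g)$ be a complete \ke manifold of dimension $r$, and let $f:M\to L$ be holomorphic. Then the pull-back of any subsolution is at most the volume form of $g$.
\end{lemma}
\begin{proof}
Let $w$ be the logarithm of the quotient of the two volume forms. Where $w>-\infty$, the map $f$ is locally biholomorphic. If $w-q$ has a local maximum at such a point, the inequality of arithmetic and geometric means gives $re^{w/r}\leq r+g^{\ol ba}q_{a\ol b}$.

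Fix $y\in M$ with $w(y)>-\infty$, let $d$ be the distance from $y$, and let $R>1$. Put $q=-2r\log(R^2-d^2)$. Then $w-q$ attains a maximum on $\{d<R\}$. At the maximum point the Laplacian comparison theorem yields $g^{\ol ba}q_{a\ol b}\leq CR^3(R^2-d^2)^{-2}$, where $d$ is replaced by Calabi's smooth upper barrier if necessary. Thus $(R^2-d^2)^2e^{w/r}\leq R^4+CR^3$ at this point, and hence at $y$. Letting $R\to\infty$ we get $w(y)\leq0$.
\end{proof}

\begin{lemma}\label{le:bounded}
All subsolutions are bounded in each of the following cases.
\begin{itemize}
\item[(i)] $T_\cF$ is locally free and $E=0$.
\item[(ii)] $E=mH$, where the effective divisor $H$ contains the singularities of $\cF$, and $m$ is sufficiently large.
\end{itemize}
\end{lemma}
\begin{proof}
Near any point of $X$ we choose a frame $e$ of $\cL$ and finitely many holomorphic vector fields $\zeta_i$ tangent to $\cF$ with two properties. Their flows preserve $X^\circ$, and at every nearby $x\in X^\circ$ some product $\zeta_{i_1}\we\dots\we\zeta_{i_r}\otimes e$ equals $a\,\xi(x)$ with $|a|\geq c>0$.

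In case (i) we take a frame of $T_\cF$. Its flows preserve $T_\cF$, and therefore the singular set. In case (ii) we take generators of $T_\cF$, multiplied by a local equation $s$ of $H$, so that they vanish on $H$. Their exterior products generate $s^r\cJ\cdot\det T_\cF$ for an ideal $\cJ$ whose zeros lie in $H$. By the Nullstellensatz $s^{m-r}\in\cJ$ for large $m$, which gives the second property. By compactness one $m$ serves for all of $X$.

The composition of the flows of $\zeta_{i_1},\dots,\zeta_{i_r}$, applied to $x$, maps a polydisc of fixed radius into the leaf through $x$. Lemma~\ref{le:schwarz} for this map gives $|a|^2|e|_h^{-2}e^{u(x)}\leq C$. Finitely many such neighborhoods cover $X$.
\end{proof}

\section{A Monge-Ampère equation for foliated manifolds}
Let $\omega$ be a \ka\ form on $X$, and let $0<\kappa\leq1$.

\begin{definition}
A smooth function $\Gamma:\R\to\R$ is {\em admissible} if
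\begin{equation}\label{eq:adm}
0\leq\Gamma'\leq1,\qquad 0\leq r\,\Gamma''\leq\Gamma'+\kappa,
\end{equation}
and if, in case $X^\circ\neq X$, it is constant near $-\infty$.
\end{definition}

Let $\alpha=\theta+t\omega$ with $1\leq t\leq T$. We study the equation
\begin{equation}\label{eq:ma}
\psi=\Gamma(\log\dF\Omega)+\kappa\log\frac{\Omega^n}{\omega^n},\qquad \Omega=\alpha+\ddb\psi>0.
\end{equation}
The first term on the right is smooth on $X$, since it is locally constant near the zeros of $\xi$. Two settings will be needed:
\begin{itemize}
\item[(A)] $\alpha$ is positive, and $\Gamma$ is any admissible function;
\item[(B)] $X^\circ=X$, the form $\theta+\omega$ is positive along the leaves, and $\Gamma(y)=y$.
\end{itemize}
Unless stated otherwise, constants depend only on $\xi$, $h$, $\omega$, $T$, and in setting (A) on a positive lower bound for $\alpha$. They do not depend on $\Gamma$ or $\kappa$.

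\subsection{Curvature of the solutions}
Let $\Omega$ be a \ka\ form with curvature tensor $R$. At a given point let $e_1,\dots,e_n$ be an $\Omega$-orthonormal basis. If the point lies in $X^\circ$, we require that $e_1,\dots,e_r$ span $T_\cF$. We apply the standard lower bound for the complex Hessian of the logarithm of the norm of a holomorphic section, first to a non-vanishing holomorphic vector field $v$, and then to $\xi$ on $X^\circ$:
\begin{align}
\ddb\log|v|^2_\Omega&\geq-R(v,\ol v,\cdot,\cdot)/|v|^2_\Omega,\label{eq:v}\\
\ddb\log\dF\Omega&\geq-\sum_{a\leq r}R(e_a,\ol e_a,\cdot,\cdot)-\theta.\label{eq:xi}
\end{align}
In \eqref{eq:v} equality holds at points where the covariant derivative of $v$ vanishes.

Now let $\Omega$ solve \eqref{eq:ma}. Put $p=\Gamma'(\log\dF\Omega)\in[0,1]$, with $p=0$ outside $X^\circ$. For a hermitian form $\gamma$ we define
$$
\Tr\gamma=p\sum_{a\leq r}\gamma(e_a,\ol e_a)+\kappa\sum_{j\leq n}\gamma(e_j,\ol e_j).
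$$
This is the derivative of the right-hand side of \eqref{eq:ma} with respect to $\Omega$.

\begin{lemma}\label{le:curv}
For every tangent vector $v$ with $|v|_\omega=1$,
\begin{equation}\label{eq:curv}
-\Tr R(v,\ol v,\cdot,\cdot)\leq\Omega(v,\ol v)-(1-p)\,\alpha(v,\ol v)-pt+C\kappa.
\end{equation}
\end{lemma}
\begin{proof}
We evaluate the complex Hessian of \eqref{eq:ma} on $v$. Using $\Gamma''\geq0$ and \eqref{eq:xi} we find
\begin{multline*}
\Omega(v,\ol v)-\alpha(v,\ol v)\geq-p\sum_{a\leq r}R(e_a,\ol e_a,v,\ol v)-p\,\theta(v,\ol v)\\
-\kappa\sum_{j\leq n}R(e_j,\ol e_j,v,\ol v)+\kappa\Ric_\omega(v,\ol v).
\end{multline*}
Since $\Omega$ is \ka, $R(e_j,\ol e_j,v,\ol v)=R(v,\ol v,e_j,\ol e_j)$. Finally $\theta(v,\ol v)=\alpha(v,\ol v)-t$.
\end{proof}

The same exchange of two pairs of indices underlies the formula $\Box\varphi=-\Theta+|A|^2$ of \cite{bcs}. There $\Theta$ is the curvature of the relative canonical bundle, $\varphi$ is the least squared length of a lift of a tangent vector of the base, and $A$ is $\ol\pt$ of the minimizing lift. We now minimize over all unit vectors instead. The term $|A|^2$ has the favorable sign, and we give it up by extending the minimizer holomorphically.

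\subsection{Estimate of the smallest eigenvalue}
Let $\lambda>0$ denote the smallest eigenvalue of $\Omega$ with respect to $\omega$.

\begin{proposition}\label{pr:lambda}
In either setting there are constants $N,c,\kappa_0>0$ such that for $\kappa\leq\kappa_0$ every smooth solution of \eqref{eq:ma} satisfies
\begin{equation}\label{eq:lambda}
\lambda\geq c\,e^{N(\min_X\psi-\psi)}.
\end{equation}
\end{proposition}
\begin{proof}
Let $B>0$ be an upper bound for the bisectional curvature of $\omega$. We choose $N$ so that $N\alpha\geq B\omega$ on $T_X$ in setting (A), and on $T_\cF$ in setting (B).

Let $x_0$ be a minimum point of the continuous function $\log\lambda+N\psi$, and put $\lambda_0=\lambda(x_0)$. Take $v\in T_{x_0}X$ with $|v|_\omega=1$ and $\Omega(v,\ol v)=\lambda_0$. We extend $v$ as a constant vector field in normal coordinates for $\Omega$ at $x_0$. The smooth function
$$
\log|v|^2_\Omega-\log|v|^2_\omega+N\psi
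$$
is at least $\log\lambda+N\psi$, with equality at $x_0$. So it has a local minimum at $x_0$, and $\Tr$ of its complex Hessian is non-negative there. We use \eqref{eq:v} as an equality for $\Omega$ and as an inequality for $\omega$:
$$
0\leq-\frac1{\lambda_0}\Tr R(v,\ol v,\cdot,\cdot)+\Tr(B\omega-N\alpha)+N\Tr\Omega.
$$
Here $\Tr\Omega=pr+\kappa n\leq2n$. By the choice of $N$, the first sum in $\Tr(B\omega-N\alpha)$ contributes at most zero. Because $\omega(e_j,\ol e_j)\leq1/\lambda_0$, the second contributes at most $C\kappa/\lambda_0$. Lemma~\ref{le:curv} now gives
$$
(1-p)\,\alpha(v,\ol v)+pt-C\kappa\leq(1+2nN)\,\lambda_0 .
$$
In setting (A) the form $\alpha$ is positive, and in setting (B) we have $p=1$. In both cases $(1-p)\alpha(v,\ol v)+pt\geq c_0>0$. For small $\kappa$ it follows that $\lambda_0\geq c$, and $\lambda e^{N\psi}\geq\lambda_0e^{N\psi(x_0)}$ implies \eqref{eq:lambda}.
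\end{proof}

\subsection{Existence of solutions}
Let $F(x,G)$ denote the right-hand side of \eqref{eq:ma}, viewed as a smooth function of $x\in X$ and of a positive hermitian form $G$ on $T_xX$.

\begin{lemma}\label{le:concave}
The function $F$ is strictly increasing and concave in $G$.
\end{lemma}
\begin{proof}
The first derivative is $\Tr$, which is positive. For $x\notin X^\circ$ concavity is that of $\log\det$. Otherwise let $\dot G$ be a hermitian matrix, written in a $G$-orthonormal basis as above, and let $\dot G_0$ be its upper left $r\times r$ block. The second derivative of $F$ in the direction $\dot G$ is
$$
\Gamma''({\rm tr}\,\dot G_0)^2-\Gamma'|\dot G_0|^2-\kappa|\dot G|^2\leq(r\Gamma''-\Gamma'-\kappa)|\dot G_0|^2\leq0
$$
by \eqref{eq:adm}.
\end{proof}

We will use the Evans-Krylov theorem in the following form \cite[Theorem 1.2]{twwy}. Let $F(x,G)$ be smooth, and let it be concave and uniformly elliptic for $G$ in a compact convex set of hermitian matrices. If $\alpha+\ddb\psi$ takes its values in this set and $F(x,\alpha+\ddb\psi)=f$, then bounds for $\sup|\psi|$ and for a Hölder norm of $f$ imply an interior $C^{2,\epsilon}$-bound for $\psi$, for some $\epsilon>0$.

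\begin{proposition}\label{pr:exist}
In setting {\rm(B)} assume that $\theta+T\omega>0$. Then in either setting, for all sufficiently small $\kappa$ independently of $\Gamma$, equation \eqref{eq:ma} has a smooth solution. It satisfies
\begin{equation}\label{eq:c0}
\min_X\Gamma\big(\log\dF(c\,\omega)\big)-C\leq\psi\leq\Gamma(C)+C.
\end{equation}
\end{proposition}
\begin{proof}
We begin with a priori estimates. At a maximum point of $\psi$ we have $0<\Omega\leq\alpha\leq C\omega$. At a minimum point we have $\Omega\geq c\,\omega$ by \eqref{eq:lambda}. Inserting these inequalities into \eqref{eq:ma} gives \eqref{eq:c0}.

The remaining bounds may depend on $\Gamma$ and $\kappa$. By \eqref{eq:lambda} and \eqref{eq:c0}, the form $\Omega$ is bounded from below by a positive multiple of $\omega$. So the first term on the right of \eqref{eq:ma} is bounded from below, and the equation bounds $\Omega^n/\omega^n$ from above. Hence $\Omega$ is uniformly equivalent to $\omega$. In particular the Laplacian of $\psi$ is bounded, which bounds $\psi$ in $C^1$. Lemma~\ref{le:concave}, the Evans-Krylov theorem with $f=\psi$, and the Schauder estimates now bound all derivatives of $\psi$.

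The linearization $\chi\mapsto\Tr\ddb\chi-\chi$ is elliptic, and it is invertible by the maximum principle. Thus the continuity method applies.

In setting (A) we use the admissible functions $s\Gamma$, $0\leq s\leq1$, for which the above bounds are uniform. For $s=0$ the equation reads $\Omega^n=e^{\psi/\kappa}\omega^n$, and it is solvable by the theorem of Aubin and Yau \cite{aubin,yau}. In setting (B) the case $t=T$ is covered by (A), and we let $t$ decrease from $T$ to $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
We apply Proposition~\ref{pr:exist} in setting (B) with $T$ large. For $t=1$ the solution $\Omega$ is a \ka\ form in the class of $\theta+\omega$.
\end{proof}

\section{Construction of the singular hermitian metric}
In the next two subsections we assume that $\alpha=\theta+\omega$ is positive.

\subsection{Comparison along the leaves}
The leaves are in general neither closed nor complete. The following comparison principle holds nevertheless.

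\begin{lemma}\label{le:comp}
Let $\psi$ be a smooth function on $X$ with $\Omega=\alpha+\ddb\psi>0$ and $\dF\Omega\leq e^\psi$. Let $u$ be an $\alpha$-subsolution on a leaf $L$ that is bounded from above. Then $u\leq\psi$ on $L$.
\end{lemma}
\begin{proof}
We may assume $u\not\equiv-\infty$. By \eqref{eq:xi}, applied to $\omega$, the function $b=\epsilon\log\dF\omega-C$ satisfies $b\leq0$ and $\alpha+\ddb b\geq\alpha/2$ on $X^\circ$ for suitable $\epsilon,C>0$. It tends to $-\infty$ at $X\setminus X^\circ$. For $0<\delta<1$ put
$$
w=(1-\delta)u+\delta b-\psi,\qquad \mu=\sup_Lw<\infty.
$$
A sequence $y_j\in L$ with $w(y_j)\to\mu$ stays in a compact subset of $X^\circ$. So we may assume that it converges to the center of a foliated chart.

Choose $\eta>0$ with $\eta\ddb|z'|^2\leq\delta\alpha/2$ on this chart. In the plaque through $y_j$ consider the closed ball $|z'-z'(y_j)|\leq R$, with $R>0$ small and fixed. As soon as $w(y_j)>\mu-\eta R^2$, the function $w-\eta|z'-z'(y_j)|^2$ attains its maximum over this ball at an interior point $x_j$, and $w(x_j)\geq w(y_j)$. Therefore $u-q$ has a local maximum at $x_j$ for
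$$
q=\big(\psi-\delta b+\eta|z'-z'(y_j)|^2\big)/(1-\delta).
$$
Along the plaque we have
$$
(1-\delta)(\alpha+\ddb q)=\Omega-\delta(\alpha+\ddb b)+\eta\ddb|z'|^2\leq\Omega.
$$
By Definition~\ref{de:sub} this gives $(1-\delta)^re^{u}\leq\dF\Omega\leq e^{\psi}$ at $x_j$. Hence
$$
\mu=\lim_{j\to\infty} w(x_j)\leq-r\log(1-\delta)+\delta\max_X|\psi|.
$$
The claim follows as $\delta\to0$.
\end{proof}

\subsection{Passage to the limit}
For a large integer $k$ set $\kappa=k^{-2}$. The non-decreasing Lipschitz function
$$
\gamma(y)=\min\big\{1,\max\{0,(1+\kappa)e^{(y+k+1)/r}-\kappa\}\big\}
$$
satisfies $r\gamma'\leq\gamma+\kappa$ almost everywhere. This inequality persists after convolution with a smooth probability density supported in $[-1,1]$. Let $\Gamma_k$ be the primitive of the convolution with $\Gamma_k(0)=0$. Then $\Gamma_k$ is admissible, and
\begin{equation}\label{eq:gamma}
\max\{y,-k-2r-2\}\leq\Gamma_k(y)\leq\max\{y,-k\}.
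\end{equation}
Let $\psi_k$ and $\Omega_k$ be the corresponding solution of \eqref{eq:ma}.

\begin{proposition}\label{pr:limit}
The function
$$
\Psi(x)=\limsup_{k\to\infty,\ y\to x}\psi_k(y)
$$
is $\alpha$-plurisubharmonic on $X$ or identically $-\infty$. Its restriction to any leaf is the largest $\alpha$-subsolution that is bounded from above.
\end{proposition}
\begin{proof}
By \eqref{eq:c0} and \eqref{eq:gamma} we have $-k-C\leq\psi_k\leq C$. The function $\Psi$ is the decreasing limit, as $K\to\infty$, of the upper semi-continuous regularizations of $\sup_{k\geq K}\psi_k$. This proves the first statement, and $\Psi\leq C$.

Proposition~\ref{pr:lambda} yields $\Omega_k\geq e^{-Ck}\omega$. Together with \eqref{eq:ma} and \eqref{eq:gamma} we get
$$
\log\dF\Omega_k\leq\psi_k-k^{-2}\log(\Omega_k^n/\omega^n)\leq\psi_k+C/k.
$$
So Lemma~\ref{le:comp} applies to $\psi_k+C/k$. It shows that $\Psi$ dominates every $\alpha$-subsolution that is bounded from above.

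It remains to show that $\Psi|L$ is an $\alpha$-subsolution. We follow the method of Barles and Perthame \cite{b-p}. Let $x\in L$ and $q$ be as in Definition~\ref{de:sub}, and take a foliated chart centered at $x$. After adding a constant and $|z'|^4$ to $q$, we may assume that $\Psi-q$ has the strict maximum $0$ at $x$ on the plaque $z''=0$.

Let $x_\ell$ be a maximum point of $\Psi-q(z')-\ell|z''|^2$ on a small closed polydisc. By upper semi-continuity, $x_\ell\to x$ and $\Psi(x_\ell)\to\Psi(x)$ as $\ell\to\infty$. Fix a large $\ell$, and set
$$
q_\ell=q(z')+\ell|z''|^2+|z-x_\ell|^4.
$$
Then $\Psi-q_\ell$ has a strict local maximum at $x_\ell$. By the definition of $\Psi$, along a subsequence the functions $\psi_k-q_\ell$ have local maxima at points $y_k\to x_\ell$ with $\psi_k(y_k)\to\Psi(x_\ell)$. At $y_k$ we have $0<\Omega_k\leq\alpha+\ddb q_\ell$. Hence \eqref{eq:ma} and \eqref{eq:gamma} give
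$$
\psi_k(y_k)\leq\max\{\log\dF(\alpha+\ddb q_\ell)(y_k),\,-k\}+C_\ell\,k^{-2}.
$$
As $k\to\infty$, we see that $\alpha+\ddb q_\ell$ is semi-positive at $x_\ell$, and that $\dF(\alpha+\ddb q_\ell)\geq e^\Psi$ there. The restriction of this form to the plaque at $x_\ell$ is $\alpha+\ddb q$. We conclude by letting $\ell\to\infty$.
\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem~\ref{th}]
In case (b) we apply Theorem~\ref{th2} to $\tau\omega$ for all $\tau>0$, which shows that $K_\cF$ is nef. So it suffices to treat case (a). We only use that $\cL$ is nef, and allow $E\neq0$.

For $\tau>0$ there is a smooth function $f_\tau$ with $\theta+\ddb f_\tau+\tau\omega>0$. Replacing $h$ by $he^{-f_\tau}$ adds $\ddb f_\tau$ to $\theta$ and subtracts $f_\tau$ from all subsolutions. We apply Proposition~\ref{pr:limit} with this metric and with $\tau\omega$ in place of $\omega$, and then return to $h$. We obtain a function $\Psi_\tau$ on $X$ that is $(\theta+\tau\omega)$-plurisubharmonic or identically $-\infty$. On every leaf it is the largest $(\theta+\tau\omega)$-subsolution that is bounded from above.

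For $0\leq\tau'<\tau$, a $(\theta+\tau'\omega)$-subsolution is also a $(\theta+\tau\omega)$-subsolution. So the functions $\Psi_\tau$ decrease as $\tau\downarrow0$ on $X^\circ$, and hence on $X$. Their limit $\Psi$ is $\theta$-plurisubharmonic or identically $-\infty$. It is bounded from above, and it dominates all bounded subsolutions.

Suppose that $\Psi|L-q$ has a strict local maximum at $x$ with $\Psi(x)>-\infty$. As the convergence is decreasing, $\Psi_\tau|L-q$ has local maxima at points $x_\tau\to x$ with $\Psi_\tau(x_\tau)\to\Psi(x)$. The inequalities of Definition~\ref{de:sub} pass to the limit, so $\Psi|L$ is a subsolution. The required metric is $he^{-\Psi}$.

If $T_\cF$ is locally free and $E=0$, all subsolutions are bounded by Lemma~\ref{le:bounded}. The volume form of a complete \ke metric on a leaf is a subsolution, and it is the largest one by Lemma~\ref{le:schwarz}.
\end{proof}

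\begin{proof}[Proof of Corollary~\ref{co:one}]
By Theorem~\ref{th} the function $\Psi$ is finite on the given leaf, so $\Psi\not\equiv-\infty$. Let $f:\C\times\Delta^{r-1}\to L$ have generic rank $r$. We apply Lemma~\ref{le:schwarz} to polydiscs whose first radius tends to infinity. It follows that $\Psi=-\infty$ on an open subset of $L$, and hence on $L$. So all such leaves lie in the pluripolar set $\{\Psi=-\infty\}$.

Let $S$ be the absolutely continuous part of the current $\theta+\ddb\Psi$. In a foliated chart put $v=\rho+\Psi$, and let $P$ be a constant positive hermitian $r\times r$ matrix of determinant one. By \eqref{eq:sub}, the inequality $P^{\ol ba}v_{a\ol b}\geq re^{v/r}$ holds on every plaque in the viscosity sense. By sup-convolution (cf.\ \cite[Section 1]{egz}) it holds there in the sense of distributions, and by Fubini's theorem it holds on the chart. A countable dense set of matrices $P$ now gives $\dF S\geq e^\Psi$ almost everywhere. Thus $\int_XS^r\we\omega^{n-r}>0$. For a positive current in a nef class this integral is at most the corresponding intersection number \cite[Lemma 4.4]{bou}. Hence $c_1(K_\cF)^r\neq0$.
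\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:aff}]
Take $E=mH$ with $m$ so large that $\cL$ is nef and Lemma~\ref{le:bounded}\,(ii) applies. Then $X^\circ=X\setminus H$, and all subsolutions are bounded. The proof of Theorem~\ref{th} gives the claim.
\end{proof}

\begin{remark}\label{re:nef}
Theorem~\ref{th}\,{\rm(a)} fails without nefness. Let $C$ be a curve of genus at least two, blow up a point of $C\times C$, and let $\cF$ be induced by the first projection. Apart from the exceptional curve, one leaf is $C$ minus a point, and all others are copies of $C$. The Poincaré metric of the punctured leaf is strictly larger than that of $C$. So the leafwise volume form differs from a smooth one on a non-empty set of measure zero, and its logarithm is not plurisubharmonic. Here $K_\cF$ has degree $-1$ on the exceptional curve.
\end{remark}

\end{document}
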